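\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{cite}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{convention}[thm]{Convention}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Classifying Almost All Log del Pezzo Surfaces]{Classifying Almost All Log del~Pezzo Surfaces Using Toric Degenerations}
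\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $k$ there are finitely many $\Q$-Gorenstein deformation families of del~Pezzo surfaces whose general member is $1/k$-log canonical. We classify all of them, apart from a proportion at most $\exp(-k^{1-o(1)})$, by an explicit set of Fano polygons. No assumption is made on the index, the Picard number or the type of the singularities. In particular almost every family of log del~Pezzo surfaces contains a toric surface, and so lies within reach of the classification proposed by mirror symmetry. The proof attaches an integral affine manifold to each surface and compares numbers of convex lattice chains in these manifolds.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A log del~Pezzo surface is a complex projective surface with quotient singularities and ample anticanonical class. These surfaces form infinitely many deformation families, and the known classifications fix some invariant in advance. Alexeev--Nikulin~\cite{AN} treat index at most two and Fujita--Yasutake~\cite{FY} index three, while Corti--Heuberger~\cite{CH} and Cavey--Prince~\cite{CP} prescribe the singularities. In this article we consider all the families together and classify almost all of them.

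Mirror symmetry suggests what form such a classification should take. A Fano polygon $P$ determines a toric surface $X_P$, through its spanning fan, and hence a $\Q$-Gorenstein deformation family. Families which arise in this way are said to be of \emph{class~TG}. Conjecture~A of~\cite{Overarching} asserts that they correspond to mutation classes of polygons; see Kasprzyk--Nill--Prince~\cite{KNP} for the first cases and Corti~\cite{Corti} for a sketch of a general proof. Prince~\cite{Prince} reconstructs the family of $X_P$ from an affine manifold with singularities by means of the Gross--Siebert algorithm.

All of this takes a toric surface as its starting point, and some families contain none. Three of the $29$ families in~\cite{CH} are not of class~TG, and neither is any member of the infinite series of Johnson--Koll\'ar~\cite{JK}. One would therefore like to know how much of the classification problem is seen by polygons. Alexeev's boundedness theorem~\cite{Alexeev} makes this a precise question. Call a surface \emph{$1/k$-log canonical} if all its log discrepancies are at least $1/k$, and let $\cF_k$ be the set of families whose general member has this property. Each $\cF_k$ is finite, and every family lies in $\cF_k$ for large $k$.

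We prove that the proportion of $\cF_k$ which is of class~TG tends to one. Moreover almost every family comes from a unique polygon in a simple normal form, and this polygon can be mutated in at most one direction. Thus the case of a single smoothing direction, which appears in~\cite[\S11.2]{Prince} as an example without scattering, is the typical case among all log del~Pezzo surfaces.

\begin{remark}
The closest counts that we know of concern surfaces which are assumed to have a torus action. H\"attig--Hausen--Springer~\cite{HHS} list those which are $1/k$-log canonical for $k\leq3$, and Bohnert--Springer~\cite{BS} list the toric ones for $k\leq6$. Our main tools are Shokurov's complements~\cite{Shokurov}, the affine manifold of Gross--Hacking--Keel~\cite{GHK}, and the B\'ar\'any--Pach bound for the number of lattice polygons~\cite{BP}. We use neither Conjecture~A nor any mirror theorem.
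\end{remark}

\subsection*{Overview}

Recall that a lattice polygon $P\subset\R^2$ is \emph{Fano} if its vertices are primitive and the origin is an interior point. An edge is \emph{residual} if its lattice length is less than its height, that is, its lattice distance from the origin. Write $A_P(u)=\min\{t\geq0: u\in tP\}$. The surface $X_P$ is $1/k$-log canonical exactly when $A_P\geq1/k$ on $\Z^2\setminus\{0\}$.

\begin{definition}\label{def:standard}
Let $k\geq2$. A Fano polygon $P$ is \emph{standard of level $k$} if, in some integral co-ordinates $(x,y)$:
\begin{enumerate}
\item $P$ lies in the half-plane $y\geq-1$ and has a vertex with $y\geq2$;
\item every edge not contained in the line $y=-1$ is residual;
\item $A_P\geq1/k$ on $\Z^2\setminus\{0\}$, and $A_P(\pm1,0)<2/k$.
\end{enumerate}
Let $\cS_k$ be the set of these polygons up to $\GL_2(\Z)$.
\end{definition}

\begin{thm}\label{thm:main}
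Sending $P$ to the family of $X_P$ defines an injection $\cS_k\rightarrow\cF_k$. For every $\eta>0$ and all sufficiently large $k$,
\[
|\cF_k\setminus\cS_k|\leq\exp\big(-k^{1-\eta}\big)\,|\cF_k|.
\]
\end{thm}

The geometry of a family in $\cS_k$ can be read off from its polygon. Let $n\geq0$ be the lattice length of $P\cap\{y=-1\}$.

\begin{cor}\label{cor:main}
For large $k$, all but a proportion $\exp(-k^{1-\eta})$ of the families in $\cF_k$ have the following properties.
\begin{itemize}
\item The family is of class~TG.
\item Its general member $X$ has only cyclic quotient singularities, carries a $\C^\times$-action, and has $h^0(-K_X)=2$.
\item The minimal resolution of $X$ is the blow-up of a smooth toric surface at $n$ points of a single toric curve.
\item The mutation class of its standard polygon has at most $n+1$ elements.
\end{itemize}
\end{cor}

Section~\ref{sec:affine} constructs the affine manifold of a surface, and Section~\ref{sec:outline} outlines the argument. The geometry is in Sections~\ref{sec:profiles}--\ref{sec:wide} and the combinatorics in Section~\ref{sec:arches}. We combine them in Section~\ref{sec:proof}.

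\section{Log del Pezzo Surfaces and Affine Manifolds}
\label{sec:affine}

In this section we attach an affine manifold with a convex function to a log del~Pezzo surface. For a toric surface with its toric boundary these are $\R^2$ and $A_P$.

\subsection{Families}

The $\Q$-Gorenstein deformations of a quotient singularity are the equivariant deformations of its Du~Val canonical cover, so they are unobstructed. On a log del~Pezzo surface there are no local-to-global obstructions~\cite[Proposition~3.1]{HP}; see also~\cite[Lemma~6]{Overarching}. Hence the moduli stack is smooth, and each \emph{family}, meaning connected component, is irreducible. The general member of a family has no Du~Val points, and its cyclic quotient singularities are cones over residual edges. Such singularities are $\Q$-Gorenstein rigid~\cite{AK}.

\begin{convention}
Throughout, $k$ is large and $X$ is a general member of a family in $\cF_k$. Constants implied by $O(\cdot)$ are absolute.
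\end{convention}

\begin{notation}
Let $\pi\colon Y\rightarrow X$ be the minimal resolution and write
\[
L=-\pi^*K_X=-(K_Y+\Delta).
\]
A curve $C\subset Y$ is \emph{exceptional} if $\pi$ contracts it. Its \emph{weight} is $b(C)=-C^2$, its coefficient in $\Delta$ is $c(C)$, and $a(C)=1-c(C)$. Thus $1/k\leq a(C)\leq1$, and $L\cdot C\geq0$ with equality exactly when $C$ is exceptional.
\end{notation}

Since $X$ has no Du~Val points, every exceptional curve has $c(C)>0$. Every other negative curve is a $(-1)$-curve. For a smooth rational curve, adjunction gives
\begin{equation}\label{eq:degree}
L\cdot C=2-b(C)a(C)-\big(\Delta-c(C)C\big)\cdot C.
\end{equation}

\begin{lem}\label{lem:basic}
All weights are at most $2k$. Moreover:
\begin{enumerate}
\item if an exceptional curve $C$ meets another curve $E$ then $c(C)\geq c(E)/2$;
\item if $C_1,\dots,C_{\ell+1}$ is a chain of exceptional curves, the first $\ell\geq0$ of weight $2$ and the last of weight at least $3$, then $c(C_1)\geq1/(2\ell+3)$.
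\end{enumerate}
\end{lem}
\begin{proof}
The first two assertions follow at once from \eqref{eq:degree}. For the last put $c_0=0$ and $c_j=c(C_j)$. By \eqref{eq:degree} this sequence is concave and $3c_{\ell+1}\geq1+c_\ell$. Hence $1\leq2c_{\ell+1}+(c_{\ell+1}-c_\ell)\leq(2\ell+3)c_1$.
\end{proof}

\subsection{Complements}

An \emph{$N$-complement} of $X$ is a $\Q$-divisor $D\geq0$ such that $(X,D)$ is log canonical and $N(K_X+D)\sim0$. Given one, we put
\[
D_Y=\Delta+\pi^*D,\qquad S=\lfloor D_Y\rfloor.
\]
Note that $D_Y\geq\Delta$, so every exceptional curve appears in $D_Y$. We use three known results.
\begin{itemize}
\item There is an even integer $N$ such that every log del~Pezzo surface has an $N$-complement~\cite{Shokurov},~\cite[Theorem~1.7]{Birkar}.
\item If $X$ has a complement of coregularity zero then it has a $2$-complement~\cite[Theorem~4]{FFMP}. This applies whenever $S$ has a node.
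\item The non-klt locus of $(Y,D_Y)$ has at most two connected components, and if it has two then the pair is plt~\cite[Proposition~4.37]{Kollar}.
\end{itemize}
We fix an $N$-complement of $X$, taking a $2$-complement if there is one.

\begin{lem}\label{lem:boundary}
Suppose that $S$ has at least three components. Then $S$ is a cycle or a chain of smooth rational curves, and $D_Y-S$ is disjoint from every component with two neighbours. We have
\begin{equation}\label{eq:charge}
\sum_{C\subset S}\big(b(C)-3\big)\geq-12.
\end{equation}
If $S$ is a chain, its inner components span a negative semi-definite lattice.
\end{lem}
\begin{proof}
The pair is not plt, so $S$ is connected and is the whole non-klt locus. In particular $S$ has a node and $D$ is a $2$-complement. By adjunction each component $C$ is smooth and rational with $(D_Y-C)\cdot C=2$. This proves the first assertion.

If $S$ is a cycle then $K_Y+S$ is effective, so $D_Y=S$ is anticanonical. For an anticanonical cycle of length $r$ on a rational surface, Noether's formula gives Picard number $10+\sum(b-2)$. The components span a lattice of rank at least $r-2$, and \eqref{eq:charge} follows. This is the familiar non-negativity of the charge~\cite{Friedman}.

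If $S$ is a chain then $D_Y=S+\frac12R$, where $R$ is reduced and has intersection number two with each end of $S$. Suppose that $R$ meets an end at only one point, and blow this point up. If it is a double point of $R$, the chain gains a component and $\sum(b-3)$ drops by one. If it is a point of tangency, the sum increases by one and we arrive in the previous case. Repeating this, we may assume that $R$ meets each end transversally at two points. The sum has not increased, and the original inner components are untouched.

Take the double cover branched along $R\sim-2(K_Y+S)$. Its singularities are Du~Val and lie away from the preimage $\widetilde S$ of $S$. On its minimal resolution $\widetilde S$ is an anticanonical cycle of rational curves, so this surface is rational. The cycle consists of two disjoint copies of the inner part of $S$, together with a curve of weight $2b$ over each end of weight $b$. Applying \eqref{eq:charge} to $\widetilde S$ gives $2\sum(b-3)+6\geq-12$. The last assertion follows from the Hodge index theorem, applied to the two disjoint copies.
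\end{proof}

\subsection{The affine manifold}

Assume that $S$ has at least three components $S_i$, numbered consecutively. The following construction is that of~\cite{GHK}, allowing chains as well as cycles.

\begin{construction}
For each node $S_i\cap S_{i+1}$ take a quadrant with lattice basis $u_i,u_{i+1}$. Glue these along their rays to form a space $B$, and extend the integral affine structure across the interior rays by declaring
\[
u_{i-1}+u_{i+1}=b(S_i)\,u_i.
\]
Let $A\colon B\rightarrow\R$ be linear on each quadrant with $A(u_i)=a(S_i)$, and put $\Pi=\{A\leq1\}$. We call $u_i$ a \emph{corner} if $S_i$ has two neighbours and is not exceptional.
\end{construction}

Blowing up a node of $S$ subdivides a quadrant and does not change $B$. The value of $A$ at a primitive vector is the log discrepancy over $X$ of the corresponding divisor. Hence
\begin{equation}\label{eq:hollow}
\begin{aligned}
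&A(u)\geq1/k &&\text{for every lattice point $u\neq0$,}\\
&A(u)\geq2/k &&\text{if in addition $u$ is not one of the $u_i$.}
\end{aligned}
\end{equation}
In particular each quadrant meets $\Pi$ in area at most $k^2/2$. If $S_i$ has two neighbours then \eqref{eq:degree} reads
\begin{equation}\label{eq:convex}
L\cdot S_i=A(u_{i-1})+A(u_{i+1})-b(S_i)A(u_i).
\end{equation}
So $A$ is locally convex away from the origin, and it bends exactly along the corners.

A \emph{sector} of $B$ will always have rational boundary rays. By developing it into $\R^2$ we can compare its angle with $\pi$, and we call it \emph{convex} if the angle is at most $\pi$.

\begin{lem}\label{lem:angle}
If $S$ is a chain then $B$ is a convex sector. If $S$ is a cycle, the complement of a sector of angle $\pi$ is convex.
\end{lem}
\begin{proof}
Consider a sector of angle at least $\pi$. After blowing up nodes we may assume that it runs from $u_i$ to $u_j$. Let $g$ be the linear function on it with $g(u_i)=0$ and $g(u_{i+1})=1$, and let $l>i$ be the first index with $g(u_l)\leq0$. The divisor $G=\sum_{i<m<l}g(u_m)S_m$ has $G\cdot S_{l-1}=-g(u_l)$ and is orthogonal to its other components. If the angle is $\pi$ then $G^2=0$. If it is larger then either $G^2>0$, or $l<j$ and $(G+\epsilon S_l)^2>0$ for small $\epsilon>0$.

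The first assertion now follows from Lemma~\ref{lem:boundary}. The second holds because a non-zero effective divisor of square zero cannot be disjoint from a divisor of positive square.
\end{proof}

\section{From Affine Manifolds to Families: an Outline}
\label{sec:outline}

There are at most $\exp(O(\alpha^{1/3}))$ lattice polygons of area $\alpha$, and we shall see that $\Pi$ can have area of order $k^3$. The count is dominated by surfaces for which $\Pi$ is about this large, and there is room to lose factors such as $\exp(O(k^{8/9}))$. We proceed in four steps.
\begin{enumerate}
\item In Section~\ref{sec:profiles} we show that the weights of $S$ determine the family up to $k^{O(\log k)}$ choices. It then remains to count the regions $\Pi$.
\item In Section~\ref{sec:plateaux} we show that if $\Pi$ is large then almost all its area lies over a segment of a line $y=1$ on which $A$ is nearly constant. This \emph{plateau} has length at most about $2k$.
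\item In Section~\ref{sec:wide} we show that if the plateau is nearly this long, and $B$ contains the whole half-plane $y\geq0$, then the family is standard.
\item In Section~\ref{sec:arches} we show that every other shape can be modified in very many ways to give $1/k$-log canonical toric surfaces. The other shapes are therefore rare.
\end{enumerate}

\begin{convention}
Fix $0<\theta<1/50$ and put $\delta=k^{-\theta}$. How large $k$ must be will depend on $\theta$.
\end{convention}

\section{Families with a Given Boundary}
\label{sec:profiles}

\begin{definition}
The \emph{profile} of $(X,D)$ is the dual graph of $S$, with each component $C$ labelled by $\max(b(C),0)$.
\end{definition}

\begin{prop}\label{prop:profile}
At most $(k+r)^{O(\log k)}$ families in $\cF_k$ have a given profile with $r$ vertices.
\end{prop}

We first find a model of bounded complexity under $Y$. Bounded ruled models are used in a similar way in~\cite{Alexeev,CTW}. We discard the case $Y=\P^2$, and write $D_V$ for the image of $D_Y$ on a surface $V$ dominated by $Y$.

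\begin{lem}\label{lem:model}
There are a birational morphism $Y\rightarrow V$ to a smooth surface and a reduced divisor $\Gamma\subset V$ such that:
\begin{enumerate}
\item every exceptional curve of $Y$ maps into $\Gamma$;
\item near each point blown up by $Y\rightarrow V$, the divisor $\Gamma$ has simple normal crossings and contains the support of $D_V$;
\item $\Gamma$ has $O(1)$ components and nodes, its components have weights $O(k)$ in absolute value, and the pairs $(V,\Gamma)$ lie in $O(k)$ irreducible equisingular families.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a $\P^1$-fibration on $Y$, and consider the contractions $Y\rightarrow\F_e$ over $\P^1$. By a \emph{centre} we mean a point, possibly infinitely near, which is blown up by such a contraction. As $D_Y\geq0$, the boundary has multiplicity at least one at every centre. Let $e_0\geq2N$ be a constant, to be chosen below.

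Suppose that some contraction has $e\leq e_0$. Then $(\F_e,D_{\F_e})$ belongs to a bounded family. Obtain $V$ by blowing up only those centres at which the total transform of the support of $D_{\F_e}$ fails to have simple normal crossings, and let $\Gamma$ be this total transform. After stratifying the bounded family we obtain $O(1)$ equisingular families.

Now suppose that $e>e_0$ for every contraction. If the negative section has coefficient $t$ in the boundary then adjunction gives $(1-t)e\leq2$, so $t=1$. Fix one such section $\sigma$, and let $H$ be the horizontal part of $D_Y-\sigma$, which has degree one on the fibres. We keep the same names for their images. Choose the contraction which minimises $H^2$. An elementary transformation at a centre where $H$ has multiplicity $m$ changes $H^2$ by $1-2m$. Hence $H$ has multiplicity at most $1/2$ at every centre. The negative section of this model is $\sigma$ or $H$, and $e\leq2k$ by Lemma~\ref{lem:basic}. Since $(D_{\F_e}-\sigma)\cdot\sigma=2$, at most $2N$ fibres meet $\sigma$ at a point of $D_{\F_e}-\sigma$. Call these fibres \emph{special}.

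If $H$ is a section with coefficient one, no centre lies on it. We take $V=\F_e$ and let $\Gamma$ be the support of $D_V$.

Otherwise let $V$ be obtained by blowing up only those centres which lie on $H$, and let $\Gamma$ be the total transform of $\sigma$ and the special fibres. These centres all lie over special fibres, and we claim that there are $O(1)$ of them. There are at most $N$ branches of $H$ at each fibre, so it is enough to follow one branch.
\begin{itemize}
\item At most $2N$ centres on the branch lie on $\sigma$, because $H\cdot\sigma\leq2$.
\item At most $N$ lie on two fibre components. Indeed each of these increases the multiplicity in the fibre of the new curve, and this multiplicity never decreases and is at most $N$.
\item At any other centre, the coefficient of the new curve in the boundary is smaller by at least $1/2$ than that of the fibre component through the centre. So at most two such centres occur consecutively.
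\end{itemize}
This proves the claim. Each component of $H$ has self-intersection at least $e$ on $\F_e$ and multiplicity at most $N$ at each centre. If $e_0$ is large, none of them is exceptional on $Y$. Over a fibre which is not special all centres lie on $\sigma$ and give curves of coefficient zero. This proves (1), and (2) and (3) hold by construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
Fix one of the families of pairs $(V,\Gamma)$, with its components and nodes labelled, and fix the coefficients of $D_V$ along $\Gamma$. Each blow-up in $Y\rightarrow V$ is of one of two kinds. A \emph{toric} blow-up is at a node of the total transform of $\Gamma$. An \emph{interior} blow-up is at a smooth point of a component with coefficient one. The latter produces a curve of coefficient zero, which cannot be exceptional and so is never blown up again. Thus $Y$ is obtained by toric blow-ups followed by interior blow-ups at distinct points.

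Once we fix the toric blow-ups and the number of interior blow-ups on each curve, the surfaces $Y$ vary over an irreducible base with a constant configuration of exceptional curves. Contracting these gives an equisingular, hence $\Q$-Gorenstein, family in which ampleness of $-K$ is an open condition. So these data determine the family of $X$, and we count them. There are $k^{O(1)}$ choices for the interior blow-ups on components of $\Gamma$. It remains to consider the chain of curves over each of the $O(1)$ nodes of $\Gamma$.

Suppose first that a branch at the node has coefficient less than one. The curves in the chain correspond to primitive vectors in a quadrant, and there are no interior blow-ups on them. The log discrepancy with respect to $D_V$ is a non-zero linear function on the quadrant, with values in $\{1/N,\dots,1\}$ at these vectors. So they lie on $N$ lines. One of their co-ordinates is at most $N$, and the other is then $O(k)$ because weights are $O(k)$. As in \eqref{eq:convex}, the log discrepancy over $X$ is a convex function on the quadrant which bends at the $(-1)$-curves and equals one there. So each of the $N$ lines contains at most two $(-1)$-curves. These determine the chain, since between them it is a minimal resolution. There are $k^{O(1)}$ possibilities.

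Suppose next that both branches have coefficient one. Then the chain is part of $S$, so there are $O(r^2)$ choices for its weights $b_i$. We must bound the choices for the numbers $n_i$ of interior blow-ups, knowing that the chain with weights $b_i-n_i$ is negative definite. A curve with $b_i=1$ has $n_i=0$. Contract such curves repeatedly until all $b_i\geq2$. The inequalities $a_{i-1}+a_{i+1}\geq b_ia_i$ given by \eqref{eq:convex} persist. Hence the sequence $a_i\in[1/k,1]$ is convex and, moving away from its minimum, it at least doubles after each curve with $b_i\geq3$. There are therefore $O(\log k)$ such curves, and each has $n_i\leq2k$. In each of the $O(\log k)$ runs of weight $2$, negative definiteness forces $\sum n_i\leq1$. This leaves $(k+r)^{O(\log k)}$ possibilities.
\end{proof}

\section{Plateaux}
\label{sec:plateaux}

In this section and the next we assume that $S$ has at least three components and that $\Pi$ has area at least $k^{8/3}$.

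\subsection{Choosing co-ordinates}

\begin{lem}\label{lem:thin}
Let $\Sigma$ be a convex sector such that $\Pi\cap\Sigma$ has area at least $k^{8/3}/10$. There is a primitive integral linear function $y$ on $\Sigma$ such that $|y|\leq2k$ on $\Pi\cap\Sigma$, and the part of $\Pi\cap\Sigma$ outside $0\leq y\leq k$ has area $O(k^2)$.
\end{lem}
\begin{proof}
The convex set $\Omega=\frac1k(\Pi\cap\Sigma)$ has area $M\geq k^{2/3}/10$, and by \eqref{eq:hollow} it has no interior lattice points. Such a set has lattice width at most $1+2/\sqrt3<3$ by~\cite{Hurkens}. Let $y$ realise this width. The length of the slice $\Omega\cap\{y=t\}$ is concave in $t$. It has a maximum of at least $M/3$, attained in some interval $[j,j+1]$ with $j\in\Z$. If $\Omega$ extends beyond either end of this interval, the slice at that end has length at most one. By concavity all slices beyond it have length at most one, and $\Omega$ extends only by $O(1/M)$. As $0\in\Omega$ we have $j\in\{0,-1\}$, and we change the sign of $y$ if necessary.
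\end{proof}

\begin{lem}\label{lem:coordinates}
The components of $S$ can be numbered consecutively $S_1,\dots,S_r$ so that the sector from $u_1$ to $u_r$ is the union of two convex sectors with a common ray, and there are integral co-ordinates $(x,y)$ on its development such that:
\begin{enumerate}
\item the common ray is spanned by a lattice point $(x_0,1)$;
\item in each sector $\Pi$ has area at least $k^{8/3}/10$;
\item in each sector $y$ satisfies the conclusion of Lemma~\ref{lem:thin}.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:angle} some convex sector $\Sigma$ contains at least half the area of $\Pi$, and if $S$ is a chain we take $\Sigma=B$. Choose $y$ by Lemma~\ref{lem:thin}. The part of $\Pi$ between the rays through $(x,1)$ and $(x+1,1)$ has area at most $2k^2$. So some lattice point $(x_0,1)$ divides $\Sigma$ into two halves, each meeting $\Pi$ in area at least $k^{8/3}/5$. If $S$ is a chain we are done.

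If $S$ is a cycle, enlarge one half, away from $(x_0,1)$, until it has angle $\pi$ or reaches the other half. The complementary sector is convex by Lemma~\ref{lem:angle}. Now delete the interior of a quadrant containing the ray at which we stopped, which loses area at most $k^2/2$. This gives (1) and (2). Apply Lemma~\ref{lem:thin} to each new sector. The resulting function is again $y$: a region on which two independent integral functions are bounded by $2k$ has area $O(k^2)$, and the sign is fixed by the position of the bulk of the area.
\end{proof}

From now on $\Pi$ denotes the part lying in these two sectors. We call them \emph{right} and \emph{left}, and arrange that the right sector contains $u_1$ and lies on the side of increasing $x$. Put $d=(1,0)$. We say that the right sector is \emph{complete} if it contains $d$, and that the left sector is complete if it contains $-d$.

Put $\phi(x)=A(x,1)$. This is a convex function on an interval $J$, and $\phi\geq1/(2k)$. The part of $\Pi\cap\{y>0\}$ with $x/y$ in a subinterval $J'$ has area $\frac12\int_{J'}\phi^{-2}$. In particular:
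\begin{equation}\label{eq:steep}
\text{if $\phi$ is monotone on $J'$ with $|\phi'|\geq\tau$, this area is at most $k/\tau$.}
\end{equation}

\begin{definition}
Let $\lambda=k^{-3/2}$. The \emph{plateau} $I\subset J$ is the set of points at which $\phi$ has a supporting line with slope in $[-\lambda,\lambda]$. Let $x_1$ and $x_2$ be the least and greatest integers in the interior of $I$, and put
\[
w=x_2-x_1,\qquad \mu=\max\nolimits_I\phi.
\]
We call $X$ \emph{wide} if $w\geq(2-\delta)k$.
\end{definition}

If $J$ is unbounded then $|\phi'|$ tends to $A(\pm d)\geq1/k$, so $I$ is a compact interval. By \eqref{eq:steep} the part of $\Pi$ not lying over $I$ has area $O(k^{5/2})$. Lemma~\ref{lem:coordinates}(2) then shows that $x_1$ and $x_2$ exist and that $x_1+2\leq x_0\leq x_2-2$.

\subsection{The length of the plateau}

\begin{prop}\label{prop:width}
We have $w\leq2k+O(k^{1/2})$ and $\mu=O(k^{-1/2})$. If $X$ is wide then:
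\begin{enumerate}
\item if the right sector is complete, $A(d)=O(k^{-1/2})$;
\item if it is not complete, $\phi\leq(1+2\delta)/k$ on $I\cap[x_2,\infty)$.
\end{enumerate}
The corresponding statements hold on the left.
\end{prop}
\begin{proof}
Define $u_0$ in the developed picture by $u_0+u_2=b(S_1)u_1$. Extend $A$ linearly to the cone spanned by $u_0$ and $u_1$ by setting
\[
A(u_0)=1-\big(\Delta-c(S_1)S_1-c(S_2)S_2\big)\cdot S_1\leq1.
\]
By \eqref{eq:degree}, $A$ is still locally convex. Define $u_{r+1}$ and $A(u_{r+1})$ in the same way.

In any unimodular subdivision of the sector from $u_1$ to $u_r$, each ray $v$ has a weight $\beta$ determined by $v_-+v_+=\beta v$. Here $v_\pm$ are its neighbours, and we use $u_0$ and $u_{r+1}$ at the ends. If $\beta\geq1$ then $A(v_-)+A(v_+)\geq\beta A(v)$ by convexity. The sum $\sum(\beta-3)$ is unchanged by stellar subdivision. So it is independent of the subdivision, and is at least $-12$ by \eqref{eq:charge}.

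We choose a subdivision containing the rays $(x,1)$ for $x_1\leq x\leq x_2$ and no others between them. On the right put
\[
(v_{-1},v_0)=
\begin{cases}
\big((x_2,1),\,d\big)&\text{if the right sector is complete,}\\
\big((x_2-1,1),\,(x_2,1)\big)&\text{otherwise.}
\end{cases}
\]
Continue with the minimal unimodular subdivision $v_0,\dots,v_m=u_1$ of the cone spanned by $v_0$ and $u_1$, and put $v_{m+1}=u_0$. Do the same on the left. Let $\beta_j$ be the weight of $v_j$ and let $\alpha_j=A(v_j)$.

We claim that $\beta_j\geq2$ for $0\leq j<m$. For $j>0$ this is minimality. For $j=0$ in the incomplete case we have $\beta_0=1+y(v_1)\geq2$. In the complete case $v_1=(\beta_0-x_2,-1)$, and convexity of the right sector gives $\beta_0\geq x_2-x_0\geq2$.

Let $p=m$ if $\beta_m\geq2$ and $p=m-1$ otherwise, and put $q=\sum_{j=0}^{p}(\beta_j-2)$. Define $q'$ on the left in the same way. There are $w-1$ rays of weight $2$ strictly between $(x_1,1)$ and $(x_2,1)$, so
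\begin{equation}\label{eq:w}
w\leq q+q'+13.
\end{equation}
We have $\alpha_{p+1}\leq1$ and $\alpha_{-1}\leq\mu$. Summing the convexity inequalities gives
\begin{equation}\label{eq:q}
\sum_{j=0}^{p}(\beta_j-2)\alpha_j\leq(\alpha_{p+1}-\alpha_p)-(\alpha_0-\alpha_{-1})\leq1+\mu.
\end{equation}
Hence $q,q'\leq k(1+\mu)$.

Let $\phi_0=\min\phi$. As $\mu\leq\phi_0+\lambda(w+2)$, inequality \eqref{eq:w} gives $w=O(k(1+\phi_0))$. The area over $I$ is at least $k^{8/3}/10$ and at most $(w+2)/(2\phi_0^2)$. It follows that $\phi_0=O(k^{-5/6})$. Thus $w=O(k)$ and $\mu=O(k^{-1/2})$, so $q,q'\leq k+O(k^{1/2})$. This proves the first assertion.

Suppose that $X$ is wide. Then $q\geq(1-\delta)k-O(k^{1/2})$. By \eqref{eq:q} some $j\in[0,p]$ has $\alpha_j\leq(1+\frac32\delta)/k$. In the complete case the sequence $\alpha_{-1},\dots,\alpha_{p+1}$ is convex, so $A(d)=\alpha_0\leq\max(\alpha_{-1},\alpha_j)$. This proves (1).

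In the incomplete case $v_j=(x,y)$ has $y\geq1$ and $x/y\geq x_2$. Since $\phi$ increases beyond $I$, and $I$ ends at or before $x_2+1$, we have $\alpha_j=y\,\phi(x/y)\geq\phi(x_2)-\lambda$. On $I\cap[x_2,\infty)$ we have $\phi\leq\phi(x_2)+\lambda$, and (2) follows.
\end{proof}

In particular $\Pi$ has area $O(k^3)$. As it contains the lattice points $u_i$, we also have $r=O(k^3)$.

\section{Standard Polygons}
\label{sec:wide}

\subsection{Constructing the toric degeneration}

\begin{prop}\label{prop:standard}
If $X$ is wide and both sectors are complete then $X$ lies in the family of $X_P$ for some $P\in\cS_k$.
\end{prop}
\begin{proof}
Let $Y'\rightarrow Y$ be the shortest sequence of toric blow-ups after which $d$ and $-d$ are rays, and let $E$ and $E'$ be the corresponding curves. Each new ray has $A\leq\max A(\pm d)<1$ by Proposition~\ref{prop:width}. So the crepant pull-back of $\Delta$ is effective, and \eqref{eq:degree} holds on $Y'$.

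Let $G=\sum y(u)S_u$, summed over the rays $u$ of $Y'$ between $d$ and $-d$. As in Lemma~\ref{lem:angle}, $G$ is orthogonal to its components. Also $G\cdot E=G\cdot E'=1$, and $G$ meets no other component of the boundary, so $K_{Y'}\cdot G=-2$. Hence $G$ is a fibre of a $\P^1$-fibration with sections $E$ and $E'$. These are the only horizontal components of the boundary.

Let $(x_R,1)$ and $(x_L,1)$ be the rays of $G$ adjacent to $d$ and $-d$. Outside $[x_L,x_R]$ we have $|\phi'|\geq1/k$, so this interval contains $I$. Put
\[
\beta=b(E)-(x_R-x_2),\qquad\beta'=b(E')-(x_1-x_L).
\]
Contracting all components of $G$ except the one given by $(x_2,1)$ leaves $E$ and $E'$ with weights $\beta$ and $\beta'-w$. The class $E-E'$ is orthogonal to a fibre, so its square is non-positive on every such contraction. As $E\cdot E'\leq1$ we obtain
\[
w\leq\beta+\beta'+2.
\]
Let $\gamma$ be the contribution to $(\Delta-c(E)E)\cdot E$ of the curves outside $G$. Convexity gives $\phi(x_R)\leq\phi(x_2)+(x_R-x_2)A(d)$, so \eqref{eq:degree} gives
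\[
\beta A(d)\leq1+\mu-\gamma.
\]
The same holds for $E'$. Thus $\beta,\beta'\leq k+O(k^{1/2})$, and as $X$ is wide, $\beta,\beta'\geq(1-\delta)k-O(k^{1/2})$. It follows that $A(\pm d)<2/k$ and $\gamma\leq2\delta$. By \eqref{eq:hollow} we have $Y'=Y$, and $E$ and $E'$ are exceptional. By Lemma~\ref{lem:basic}(1), no exceptional curve outside $G$ meets $E$, and likewise for $E'$. In particular $E\cap E'=\varnothing$. We also note that $\beta+\beta'-w\leq2\delta k$.

Consider a singular fibre other than $G$, and let $C$ be its component meeting $E$. This is a $(-1)$-curve of multiplicity one, and $L\cdot C>0$ shows that it misses $E'$. A fibre component of multiplicity one and weight $b$ has neighbours of total multiplicity $b$. So the fibre begins with a chain $C,C_1,\dots,C_{\ell+1}$ of components of multiplicity one, in which $C_1,\dots,C_\ell$ have weight $2$ and $C_{\ell+1}$ does not. Contracting $C,C_1,\dots,C_\ell$ as well raises $(E-E')^2$ by $\ell+1$, so $\ell+1\leq2\delta k$.

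If $C_{\ell+1}$ had weight at least $3$, Lemma~\ref{lem:basic}(2) would give
\[
0<L\cdot C\leq a(E)-c(C_1)\leq\frac2k-\frac1{2\ell+3},
\]
which is false. Hence $C_{\ell+1}$ is a $(-1)$-curve and the chain is the whole fibre. Since $X$ has no Du~Val points, $\ell=0$.

Let $n$ be the number of these fibres, and contract $C$ in each. What remains is a ruled surface with two disjoint sections and one singular fibre, which is a chain joining them. Such a surface is toric. So $Y$ is the blow-up of a toric surface at $n$ points of $E$.

Let these points move along $E$ until they all reach the torus-fixed point not on $G$. The limit of $Y$ is a toric surface whose rays with $y<0$ are $n+1$ consecutive lattice points on $y=-1$. The exceptional curves persist. The limit of $L$ is nef, and the only other toric curves on which it vanishes are the $(-2)$-curves given by the inner points of this row. The relative model defined by $L$ is a $\Q$-Gorenstein degeneration of $X$ to a toric log del~Pezzo surface $X_P$.

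The polygon $P$ lies in $y\geq-1$ and agrees with $\Pi$ in $y\geq0$, so it has a vertex with $y\geq2$. Its edges off the line $y=-1$ correspond to the singular points of $X$, because no two $(-1)$-curves of $G$ are adjacent. These edges are therefore residual, and $A_P\geq1/k$ at the non-zero lattice points of their cones. At the remaining non-zero lattice points $A_P\geq1$. Hence $P\in\cS_k$.
\end{proof}

\subsection{Recovering the polygon}

Call a $(-1)$-curve on $Y$ a \emph{bridge} if it meets at least two exceptional curves. A member of $|-K_Y|$ has the form $\Delta+\pi^*D$ with $D\in|-K_X|$, so it contains every exceptional curve. It also contains every bridge, since its intersection number with a $(-1)$-curve is one.

\begin{prop}\label{prop:injective}
The map $\cS_k\rightarrow\cF_k$ is well defined and injective.
\end{prop}
\begin{proof}
Let $P\in\cS_k$ and let $Y_P$ be the minimal resolution of $X_P$. As in \eqref{eq:hollow}, $\pm d$ are rays of $Y_P$, and they give exceptional curves. The rays with $y<0$ all lie on $y=-1$, so they form a reduced fibre $F$ of the toric $\P^1$-fibration. Let $S_P$ be the chain formed by the other toric curves, so that $-K_{Y_P}\sim S_P+F$. The fibre formed by the rays with $y>0$ is reducible, and the edges at its vertices are residual. So $S_P$ consists of the exceptional curves over the residual points, together with bridges joining them.

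A general deformation $X$ of $X_P$ is locally trivial at the residual points and smooths the Du~Val point, if there is one. So $X$ is $1/k$-log canonical, and $Y$ is a deformation of $Y_P$ in which the chain $S_P$ and the pencil $|F|$ persist. Every bridge of $Y$ lies in $S_P+F'$ for a smooth fibre $F'$, and hence in $S_P$. Thus $S_P$ is the union of all exceptional curves and bridges, and its sequence of weights is an invariant of the family. These weights determine the rays of $S_P$, and one further ray at each end, up to $\GL_2(\Z)$. The convex hull of these vectors is $P$.
\end{proof}

\section{Arches}
\label{sec:arches}

We now describe and count the configurations of corners which can lie over a plateau.

\begin{definition}
An \emph{arch} is a non-empty set $Z$ of primitive vectors with $1\leq y\leq k$, each of which is a vertex of $\conv(Z\cup\{(\pm k,0)\})$. Its \emph{height} is the largest value of $y$ on $Z$. Let $\cA(\sigma)$ be the set of arches contained in $|x|\leq k+\sigma y$, and put
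\[
\cA=\cA(k),\qquad\cN=\cA\big((1-\delta/3)k\big),\qquad s=\delta^{3/2}k.
\]
Let $\cL\subset\cA$ consist of the arches which are contained in $x\leq(k-s/2)y$ and along which $y$ increases strictly from left to right.
\end{definition}

We think of the members of $\cN$ as narrow, and of the members of $\cL$ as having only a left side.

We shall use two estimates. B\'ar\'any and Pach~\cite{BP} prove that there are at most $\exp(O(\alpha^{1/3}))$ convex lattice polygons of area at most $\alpha$, up to affine automorphisms of $\Z^2$. Hence the number of vertex sets of lattice polygons or segments in $[-k^4,k^4]^2$ of area at most $\alpha$ is at most
\begin{equation}\label{eq:BP}
k^{O(1)}\exp\big(O(\alpha^{1/3})\big).
\end{equation}
An arch in $\cA$ of height $h$ spans area at most $4kh^2$.

Next let $1\leq y\leq k$ and put $\vartheta_y=\prod_{p\mid y}(1-1/p)$, the product being over primes. By inclusion--exclusion and the divisor bound, the number of integers prime to $y$ in a half-open interval of length $W$ is
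\begin{equation}\label{eq:sieve}
W\vartheta_y\big(1+O(k^{o(1)}/W)\big).
\end{equation}

\subsection{From arches to families}

\begin{prop}\label{prop:lower}
We have $|\cA|\leq k^{O(1)}|\cF_k|$.
\end{prop}
\begin{proof}
For $Z\in\cA$ let $P_Z$ be the convex hull of $Z$, $(\pm1,0)$ and $(0,-1)$. This is a Fano polygon. It lies in the convex hull of $Z$, $(\pm k,0)$ and $(0,-1)$, whose part in $y\geq0$ is $\conv(Z\cup\{(\pm k,0)\})$. Hence $\frac1kP_Z$ has no non-zero interior lattice point, and consecutive points of $Z$ span edges of $P_Z$. If such an edge is not horizontal, its length is less than $k$ and its line meets $y=0$ at a point with $|x|\geq k$. Its height is then at least $k$, so it is residual.

The singularities of a general deformation $X$ of $X_{P_Z}$ are cones over subsegments of edges of $P_Z$, by~\cite{AK}. So the family lies in $\cF_k$, and $Y$ has $O(k^3)$ exceptional curves. The toric boundary deforms with the surface since $H^1(-K)=0$, and it stays log canonical by inversion of adjunction. Thus $Y$ has a reduced nodal anticanonical divisor. By adjunction each of its components meets at most two others. It contains all exceptional curves and bridges, so these form only $O(k^6)$ chains with exceptional ends.

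Divide $Z$ at the top into a left part and a right part. If a part has at least two points, the curves strictly between its end points form a chain of bridges and of exceptional curves over residual points. This chain persists on the general member of the family. Its weights determine the part up to $\GL_2(\Z)$, and two of its points then determine it completely. So each family arises from $k^{O(1)}$ arches.
\end{proof}

\subsection{Adding a right side}

\begin{prop}\label{prop:left}
We have $|\cA|\geq\exp(k^{1-o(1)})$ and
\[
|\cL|\leq\exp\big(-\tfrac12\delta^{15/16}k\big)\,|\cA|.
\]
\end{prop}
\begin{proof}
Put $m=\lfloor\delta^{15/16}k\rfloor$ and $W=\delta^{-1/16}$. Let $Z\in\cL$ have height $h\geq\delta^{1/4}k$. Call $k+ky-x$ the \emph{deficit} of the point $(x,y)$. For $1\leq j\leq m$ choose a primitive vector in the row $y=h-m-1+j$ with deficit in $[5Wj^2,5Wj^2+W)$. By \eqref{eq:sieve} there are at least two choices for each $j$.

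The deficit of $(k,0)$ is zero. The deficit of the top point of $Z$ is at least $sh/2\geq\delta^{7/4}k^2/2$, which is much larger than $Wm^2\leq\delta^{29/16}k^2$. So along the path from $(k,0)$ through the chosen points to the top of $Z$, the deficit is an increasing convex function of $y$ which bends at each chosen point. This path is therefore the right side of an arch in $\cA$ with left side $Z$. Distinct $Z$ give distinct arches, and each gives at least $2^m$.

Taking $Z=\{(1,k)\}$ gives $|\cA|\geq2^m$. Since $\theta$ may be taken arbitrarily small and $\cA$ does not depend on it, the first assertion follows. By \eqref{eq:BP} there are $\exp(O(\delta^{1/6}k))$ arches of height less than $\delta^{1/4}k$. Hence $|\cL|\leq2^{-m}|\cA|+\exp(O(\delta^{1/6}k))$, and the second assertion follows from the first.
\end{proof}

\subsection{Widening an arch}

We cannot widen an arch by dilating it, since its points must stay primitive. Instead we shear its two sides apart and then choose the top rows afresh.

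\begin{prop}\label{prop:narrow}
We have $|\cN|\leq\exp(-\delta^4k/7)\,|\cA|$.
\end{prop}
\begin{proof}
Put
\[
\sigma=(1-\delta/3)k,\qquad t=\lfloor\delta k/3\rfloor,\qquad\nu=\lfloor\delta^3k\rfloor,\qquad W=\delta^{-2}.
\]
There are $\exp(O(\delta^{2/3}k))$ arches in $\cA$ of height less than $\delta k$. By Proposition~\ref{prop:left} this is at most $\exp(-\delta^4k)|\cA|$. So fix a height $h\geq\delta k$, and put $y_j=h-\nu+j$ for $1\leq j\leq\nu$. Fix also the \emph{base} of the arch: its points with $y\leq h-\nu$, each labelled as lying on the left or the right side.

Let $x=r_0(y)$ be the path from $(k,0)$ through the right points of the base, continued along its last edge, and let $y_0$ be the row of the last of these points. If there are none, put $r_0(y)=k+\sigma y$ and $y_0=0$. Define $l_0$ on the left in the same way, and put $g=r_0(h)-l_0(h)$. If the base occurs in $\cN$ then $0\leq g\leq4kh$.

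Consider an arch in $\cN$ with this height and base, and let $x=r(y)$ and $x=l(y)$ be its sides. Put $\rho_j=r_0(y_j)-r(y_j)$ and $\rho_j'=l(y_j)-l_0(y_j)$. Convexity says that
\begin{equation}\label{eq:cone}
0\leq\frac{\rho_1}{y_1-y_0}\leq\rho_2-\rho_1\leq\dots\leq\rho_\nu-\rho_{\nu-1},
\end{equation}
and similarly for $\rho'$. We also have $\rho_\nu+\rho_\nu'\leq g$. These conditions define a simplex $T(g)=g\,T(1)$ in $\R^{2\nu}$.

Let $e\in\R^{2\nu}$ have co-ordinates $\rho_j=\rho_j'=5Wj^2$, and put $\epsilon=13W\nu^2$. Every point of $e+[-W,W]^{2\nu}$ satisfies \eqref{eq:cone} and its left analogue strictly. Therefore, for every $g'\geq0$,
\begin{equation}\label{eq:thicken}
T(g')+e+[-W,W]^{2\nu}\subset\operatorname{int}T(g'+\epsilon).
\end{equation}
Tile $\R^{2\nu}$ by half-open cubes of side $W$. By \eqref{eq:thicken}, the cubes meeting $T(g)$ have total volume at most that of $T(g+\epsilon)$. An arch is determined by saying, for each side of each row $y_j$, either that there is no vertex there or which primitive vector is the vertex. By \eqref{eq:sieve}, once the cube is fixed there are $W\vartheta_{y_j}(1+o(\delta))$ options for each. So the number of arches in $\cN$ with the given height and base is at most
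\begin{equation}\label{eq:old}
\big(1+o(\delta)\big)^{2\nu}\,\Theta\,(g+\epsilon)^{2\nu},\qquad\text{where }\Theta=\operatorname{vol}T(1)\prod_j\vartheta_{y_j}^2.
\end{equation}

Now apply $(x,y)\mapsto(x+ty,y)$ to the right points of the base and to $r_0$, and apply $(x,y)\mapsto(x-ty,y)$ on the left. These maps preserve primitivity and fix $(\pm k,0)$. They leave $T(1)$ unchanged and replace $g$ by $g+2th$. Choose primitive vectors on both sides of each row $y_j$ so that the resulting point $(\rho,\rho')$ is interior to $T(g+2th)$. Then the right side is concave, the left side is convex, and both bend at every point of the set. The right side lies strictly to the right of the left side at $y=0$ and $y=h$, and hence throughout. Since $\sigma+t\leq k$, we have an arch in $\cA$.

By \eqref{eq:thicken}, every cube meeting $e+T(g+2th-\epsilon)$ is interior to $T(g+2th)$. So the number of new arches is at least
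\begin{equation}\label{eq:new}
\big(1-o(\delta)\big)^{2\nu}\,\Theta\,(g+2th-\epsilon)^{2\nu}.
\end{equation}
We have $\epsilon\leq13\delta^4k^2=o(\delta kh)$ and $g\leq4kh$. Thus the ratio of \eqref{eq:new} to \eqref{eq:old} is at least $(1+\delta/8)^{2\nu}\geq\exp(\delta^4k/6)$. A new arch determines $h$ and the original base, so summing over these completes the proof.
\end{proof}

\section{Counting Families of del Pezzo Surfaces}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Injectivity is Proposition~\ref{prop:injective}. We shall count the profiles of the families in $\cF_k\setminus\cS_k$. Only $k^{O(1)}$ profiles have fewer than three vertices, so we assume that $S$ has at least three components.

Between consecutive corners all weights are at least two, so the rays there form a minimal unimodular subdivision. Hence the weights inside a convex sector from $u_i$ to $u_j$ are determined by $u_i$, $u_j$ and the corners between them. These corners are the vertices of $\conv(0,u_i,\dots,u_j)$ other than $0$, $u_i$ and $u_j$.

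\emph{Small area.} Suppose that $\Pi$ has area less than $k^{8/3}$. By Lemma~\ref{lem:angle}, the $u_i$ are covered by at most two convex sectors whose boundary rays are among the $u_i$. The profile is determined by the two corresponding lattice polygons, each with three marked points, and by $O(1)$ further weights. By the B\'ar\'any--Pach bound there are $\exp(O(k^{8/9}))$ such profiles, each with $O(k^3)$ vertices.

\emph{Large area.} Otherwise we are in the setting of Section~\ref{sec:plateaux}. Apply an integral shear so that $|x|\leq w/2+2$ on $I$. In each sector $\Pi$ is convex, has area $O(k^3)$, and contains $0$ and $(x_0,1)$. So $\Pi\subset[-k^4,k^4]^2$.

Let $Z$ be the set of corners among $u_2,\dots,u_{r-1}$ with $1\leq y\leq k$ and $x/y\in I$. In each sector the other corners lie in two convex regions of area $O(k^{5/2})$, namely the part of $\Pi$ with $y>k$ and the part beyond $I$. By \eqref{eq:BP}, the set $Z$ determines the profile up to $\exp(O(k^{5/6}))$ choices.

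We claim that $Z$ is empty or an arch. Let $z=(x,y)\in Z$. As $\phi$ bends at $x/y\in I$, some line with slope less than $1/k$ in absolute value touches the graph of $\phi$ only there. The corresponding linear function on $\R^2$ equals one at $z$, and is less than one at $(\pm k,0)$ and on the rest of $Z$. This proves the claim.

If $X$ is not wide then $|x/y|\leq(1-\delta/2)k+2$ on $Z$. So $Z$ is empty or lies in $\cN$.

Suppose that $X$ is wide. By Proposition~\ref{prop:standard} one sector is not complete, and after a reflection we may assume that it is the right one. Let $Z_0$ be the part of $Z$ with $y\leq(1-3\delta)k$. An arch has at most two points in each row, so there are $\exp(O(\delta k\log k))$ choices for $Z\setminus Z_0$. Assume that $Z_0$ is not empty. At its points $\phi(x/y)=1/y\geq(1+3\delta)/k$. By Proposition~\ref{prop:width}(2) and convexity, these values of $x/y$ lie to the left of $x_2$, in a range where $\phi$ is strictly decreasing. Hence $y$ increases strictly along $Z_0$. Let $\xi$ be the largest value of $x/y$ on $Z_0$.
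\begin{itemize}
\item If $\xi\geq x_2-s$ then $\phi'\leq-\delta/(ks)$ to the left of $\xi$. By \eqref{eq:steep}, $Z_0$ spans area at most $k^2s/\delta=\delta^{1/2}k^3$. There are $\exp(O(\delta^{1/6}k))$ such sets.
\item If $\xi<x_2-s$ then the values of $x/y$ on $Z_0$ lie in an interval of length $2k-s+O(k^{1/2})$. One of $O(k)$ shears moves them into $[-k,k-s/2]$, and so moves $Z_0$ into $\cL$.
\end{itemize}

Every profile has $O(k^3)$ vertices. So Proposition~\ref{prop:profile} gives
\[
|\cF_k\setminus\cS_k|\leq e^{O(k^{8/9})}\Big(1+|\cN|+e^{O(\delta k\log k)}\big(e^{O(\delta^{1/6}k)}+|\cL|\big)\Big).
\]
We have $k^{8/9}=o(\delta^4k)$ and $\delta\log k=o(\delta^{15/16})$. By Propositions~\ref{prop:left} and~\ref{prop:narrow} the right-hand side is at most $\exp(-\delta^4k/8)|\cA|$. By Proposition~\ref{prop:lower} this is at most $\exp(-\delta^4k/9)|\cF_k|$. The theorem follows on taking $\theta<\eta/4$.
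\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $P$ be standard. By the proof of Proposition~\ref{prop:injective}, the singularities of $X$ are the residual points of $X_P$, and $Y$ is ruled with disjoint sections $E$ and $E'$ given by $\pm d$. Apart from the fibre in $S_P$, it has $n$ singular fibres, each a pair of $(-1)$-curves. Contracting those which meet $E$ gives a toric surface. The one-parameter subgroup $d$ fixes $E$ pointwise, so it acts on $Y$ and on $X$.

The number $h^0(-K)$ is constant in the family, and equals the number of integral linear functions which are at least $-1$ on $P$. By Definition~\ref{def:standard} these are $0$ and $y$.

A polygon can be mutated at an edge only if that edge is not residual. Mutation at a horizontal edge preserves the lengths and heights of the edges which are not horizontal. So the only polygons mutation equivalent to $P$ are those obtained by mutating at most $n$ times at its bottom edge.
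\end{proof}

\section{Examples}

\subsection{A standard triangle}

Let $n$ be prime to $6$ and let $P$ have vertices $(0,-1)$, $(n,-1)$ and $(-n,2)$. These sum to zero, and $X_P$ is a quotient of $\P^2$ by a cyclic group of order $n$. The two upper edges have length one and height $n$, and $A_P(\pm1,0)=3/n$. So $P$ is standard of level $k\geq2$ whenever $3k/2<n\leq3k$. The general member of the family is obtained by smoothing an $A_{n-1}$ point. It has Picard number $n$, degree $9/n$ and two singular points.

Most standard polygons have many more vertices than this. By Proposition~\ref{prop:left} and \eqref{eq:BP}, the count is dominated by polygons of area $k^{3-o(1)}$.

\subsection{Families which are not of class TG}

The Johnson--Koll\'ar surfaces~\cite{JK}
\[
X_{8j+4}\subset\P(2,2j+1,2j+1,4j+1),\qquad j\geq1,
\]
have $-K=\mathcal{O}(1)$, and so $h^0(-K)=0$. Their families contain no toric surface. Thus the number of families in $\cF_k$ which are not of class~TG tends to infinity, although by Theorem~\ref{thm:main} their proportion tends to zero.

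\section{Conclusion}

In~\cite{Prince} one starts from a polygon, forms an affine manifold, and reconstructs a family of surfaces. Here we have gone in the opposite direction, from an arbitrary family to an affine manifold and then, almost always, to a polygon. For a standard polygon all the singularities introduced in~\cite{Prince} lie on a single line. The reconstruction therefore involves no scattering for almost all families of log del~Pezzo surfaces.

Theorem~\ref{thm:main} is an asymptotic statement about the ordering by log discrepancy. It does not describe the families in $\cF_k\setminus\cS_k$, and we have not made the lower bound on $k$ explicit. The proof depends on the long thin regions which a bound on log discrepancies permits. It would be interesting to know whether class~TG still has density one when families are ordered by their Gorenstein index.

\end{document}
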